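\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\title{More than one ninth of locally soluble hyperelliptic curves
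over $\Q$ of large genus have no point of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We prove that an explicit proportion, independent of the genus, of the locally
soluble hyperelliptic curves over $\Q$ have no point over any number field of
odd degree.

Let $g\ge1$ and $n=2g+2$. An integral binary $n$-ic form $f$ with discriminant
$\Delta(f)\ne0$ defines a hyperelliptic curve of genus $g$,
\[
 C_f:\ z^2=f(x,y)=f_0x^n+f_1x^{n-1}y+\cdots+f_ny^n .
\]
We order these equations by the height $H(f)=\max|f_i|$. A \emph{proportion}
always means a lower density for this ordering. The curve is \emph{locally
soluble} if it has a point over every completion of $\Q$.

Bhargava, Gross and Wang \cite{BGW} proved that, for each $g$, a positive
proportion of the locally soluble curves have no point of odd degree. Bhargava,
Shankar and Wang \cite{BSW2} have recently extended this to number fields.
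Neither theorem specifies the proportion, and the argument of \cite{BGW} yields
a bound that is exponentially small in $g$. Our main result is the following.

\begin{theorem}\label{main}
For every $g\ge1$, more than $1/40$ of the locally soluble hyperelliptic curves
over $\Q$ of genus $g$ have no point over any extension of odd degree. For all
sufficiently large $g$, the proportion is more than $1/9$.
\end{theorem}

Let $J=J_f$ be the Jacobian of $C_f$, and let $J^1=J^1_f$ be the torsor of
divisor classes of degree one. Following \cite{BGW}, write $\Sel_2(J^1)$ for the
set of isomorphism classes of locally soluble two-covers of $J^1$. A point of
odd degree on $C_f$ gives a rational point on $J^1$, and hence an element of this
set. Theorem~\ref{main} is therefore a consequence of:

\begin{theorem}\label{selmer}
Let $\delta_g$ be the proportion of locally soluble hyperelliptic curves over
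$\Q$ of genus $g$ for which $\Sel_2(J^1)$ is empty. Then $\delta_g>1/40$ for all
$g\ge1$, and $\liminf_{g\to\infty}\delta_g>9/80$.
\end{theorem}

The constant improves if we ask only for local divisors of degree one in place
of local points.

\begin{theorem}\label{eighth}
As $g\to\infty$, a proportion of at least $1/8-o(1)$ of all hyperelliptic curves
over $\Q$ of genus $g$ have a divisor of degree one over every completion of
$\Q$ and yet have $\Sel_2(J^1)=\varnothing$. The same holds among the curves
$C_f$ for which $\Delta(f)$ is squarefree.
\end{theorem}

For these curves, $J^1$ is a locally trivial torsor of order two. Thus:

\begin{corollary}
As $g\to\infty$, the Tate--Shafarevich group of the Jacobian has an element of
order two for a proportion of at least $1/8-o(1)$ of all hyperelliptic curves
over $\Q$ of genus~$g$.
\end{corollary}

The proof in \cite{BGW} has two ingredients. The first is that the average size
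of $\Sel_2(J^1)$ is at most $2$, and we use this without change. The second, due
to T.~and V.~Dokchitser \cite[Appendix~A]{BGW}, is that the $2$-Selmer rank
$\rk_2(f)=\dim_{\F_2}\Sel_2(J_f)$ is even a positive proportion of the time.
They compare $f$ with twists $df$, where $|d|\ge2$. Only a fraction $|d|^{-n-1}$
of all forms are divisible by $d$, and this is the source of the exponential
loss. Their explicit bound, for each parity of the $2^\infty$-Selmer rank, is
$2^{-4n-4}$. Such twists also leave the family with squarefree discriminant.

We use only the twist by $-1$, which preserves the height. Call $f$
\emph{switching} if $\rk_2(f)$ and $\rk_2(-f)$ have opposite parities.

\begin{theorem}\label{parity}
The switching forms of degree $2g+2$ have a density. It is at least $21/128$ for
every $g\ge1$, and it equals $1/2+O((3/4)^g)$. In particular, each parity of the
$2$-Selmer rank occurs for a proportion of at least $21/256$, and of at least
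$1/4-O((3/4)^g)$, of all hyperelliptic curves of genus $g$.
\end{theorem}

For elliptic curves, the twist by $-1$ was used in this way by Wong \cite{Wong}
and by Bhargava and Shankar \cite[\S4.1]{BS}, who computed its effect on root
numbers. The Dokchitsers mention this approach, and note that the link between
root numbers and Selmer ranks is missing in higher genus. Morgan \cite{M1,M2},
generalizing Kramer \cite{Kr}, has since expressed the change in parity as a
product of signs given by local norm indices. The signs at large primes can be
controlled with the tail estimate of Bhargava, Shankar and Wang \cite{BSW1}. At
the wildly ramified prime $2$, however, the comparison with root numbers in
\cite{M2} requires good ordinary reduction.

Our contribution is to average the sign at $2$ over all forms directly. Modulo
$2$, the curve $z^2=f$ is typically a rational curve with $g$ geometric cusps. We
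factor the sign over the singular points, using the class groups of their
complete local rings. We then show that, once $f$ is fixed modulo $2$, these
factors are independent random variables. The factor at an ordinary cusp is that
of an elliptic curve over an unramified extension of $\Q_2$, and Tate's
algorithm reduces its mean to cubic Gauss and Jacobi sums.

Theorem~\ref{main} is best possible up to a constant factor, but it does not
determine the density. Heuristically the answer should be $3/4$: an elliptic
curve has on average two nontrivial $2$-Selmer elements, of which on average
$1/2$ should be soluble, and the model of Poonen and Rains \cite{PR} suggests the
same behavior in every genus. We do not prove this. The constant $1/8$ is the
most that our two ingredients can give in the limit. They would not rule out
that three quarters of the curves have $\#\Sel_2(J^1)=2$, one eighth have
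$\#\Sel_2(J^1)=4$, and only one eighth have an empty Selmer set.

Section~\ref{twist} states the results that we quote and reduces the problem to
counting switching forms. Section~\ref{norms} expresses norm indices in terms of
local class groups. Section~\ref{sing} proves the independence of the singular
points, Section~\ref{cusp} treats a single cusp, and Section~\ref{average}
combines the two. In Section~\ref{sol} we estimate how often $C_f$ and $C_{-f}$
are both locally soluble. The theorems above are deduced in
Section~\ref{proofs}.

\section{Selmer sets and the twist by $-1$}\label{twist}

Let $V$ be the space of binary $n$-ic forms. Forms of discriminant zero have
density and measure zero, and we discard them. For $F\subset V(\Z)$, let
$N(F;X)$ be the number of $f\in F$ with $H(f)<X$. Let $\mu_p$ be the Haar
probability measure on $V(\Z_p)$, and let $\mu_\infty$ be the uniform
probability measure on $[-1,1]^{n+1}\subset V(\R)$. We use four subsets of
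$V(\Z)$:
\begin{itemize}
\item $\cS$, the forms for which $C_f$ is locally soluble;
\item $\cD$, those for which $C_f$ has a divisor of degree one over every $\Q_v$;
\item $\cU$, those with squarefree discriminant;
\item $\Sigma$, the switching forms.
\end{itemize}

\begin{theorem}[{\cite[\S1, Theorem 6 and \S12]{BGW}}]\label{bgw}
For $f\in\cD$, the set $\Sel_2(J^1_f)$ is empty or has $2^{\rk_2(f)}$ elements,
and $\rk_2(f)\ge1$ outside a set of density zero. If $F$ is $\cS$, or $\cD$, or
a subset of $\cD$ cut out by finitely many congruence conditions, then
\begin{equation}\label{avg}
 \sum_{f\in F,\ H(f)<X}\#\Sel_2(J^1_f)\le 2N(F;X)+o(X^{n+1}).
\end{equation}
\end{theorem}

If a place $v$ does not split in $\Q(i)$, put
\[
 \nu_v(f)=\dim_{\F_2}J_f(\Q_v)/\mathrm{Nm}\,J_f(\Q_v(i)),\qquad
 \eps_v(f)=(-1)^{\nu_v(f)},
\]
where $\mathrm{Nm}$ adds a point to its conjugate. If $v$ splits, put
$\eps_v(f)=1$.

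\begin{theorem}[{\cite[Theorem 10.12]{M1}; see also \cite[\S2]{M2}}]\label{morgan}
For $f\in V(\Z)$, we have
\[
 (-1)^{\rk_2(f)+\rk_2(-f)}=\prod_v\eps_v(f).
\]
\end{theorem}

\begin{theorem}[\cite{BSW1}]\label{tail}
Fix $g$. The upper density of the forms $f$ such that $p^2\mid\Delta(f)$ for
some prime $p>M$ tends to $0$ as $M\to\infty$. The set $\cU$ has a density, which
exceeds $1/5$.
\end{theorem}

Indeed, the primes $p>X^{1/2}$ account for $o(X^{n+1})$ forms of height less than
$X$ by \cite[Theorem~5]{BSW1}, and each smaller prime accounts for
$O(X^{n+1}/p^2)$ forms by counting residue classes. The last assertion is part
of \cite[Theorem~1]{BSW1}.

\begin{proposition}\label{reduce}
Let $F$ be $\cS$, $\cD$ or $\cD\cap\cU$, and let $F^\varnothing$ be the set of
$f\in F$ with $\Sel_2(J^1_f)=\varnothing$. Then
\[
 N(F^\varnothing;X)\ge\tfrac14\,N(F\cap(-F)\cap\Sigma;X)-o(X^{n+1}).
\]
\end{proposition}

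\begin{proof}
Inequality \eqref{avg} also holds for $\cD\cap\cU$. To see this, apply it to the
forms in $\cD$ with $p^2\nmid\Delta(f)$ for all $p\le M$, and let $M\to\infty$
using Theorem~\ref{tail}.

Outside a set of density zero, a nonempty Selmer set has at least two elements,
and at least four if $\rk_2(f)$ is even. That is,
\[
 \#\Sel_2(J^1_f)+4\cdot\mathbf 1_{f\in F^\varnothing}
 \ \ge\ 2+2\cdot\mathbf 1_{\rk_2(f)\text{ even}}.
\]
Sum over $F$ and apply \eqref{avg}. Up to $o(X^{n+1})$, we find that
$N(F^\varnothing;X)$ is at least half the number of $f\in F$ with $H(f)<X$ and
$\rk_2(f)$ even. Finally, $f\mapsto-f$ is an involution of
$F\cap(-F)\cap\Sigma$ that preserves the height and reverses the parity of
$\rk_2$.
\end{proof}

\section{Norm indices and local class groups}\label{norms}

For $f\in V(\Z_p)$, let $\cX_f$ be the double cover $z^2=f$ of $\PP^1_{\Z_p}$. The
module
\[
 \Lambda=H^1(\cX_f,\cO)=H^1(\PP^1_{\Z_p},\cO(-g-1))\cdot z
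\]
is a lattice in the Lie algebra of $J_f$. For a finite extension $K/\Q_p$, we
normalize the Haar measure on $J_f(K)$ by giving the lattice
$\Lambda\otimes\cO_K$ volume one. The next lemma is a variant of a formula of
Kramer and Tunnell \cite[\S7]{KT}; compare \cite[\S3]{M2}.

\begin{lemma}\label{volume}
If $p$ does not split in $\Q(i)$, then
\[
 2^{\nu_p(f)}=|2|_p^{-g}\,
 \frac{\vol J_f(\Q_p)\,\vol J_{-f}(\Q_p)}{\vol J_f(\Q_p(i))}.
\]
\end{lemma}

\begin{proof}
The substitution $z\mapsto iz$ identifies $J_{-f}(\Q_p)$ with the kernel of
$\mathrm{Nm}$. Consider the addition map
$J_f(\Q_p)\times J_{-f}(\Q_p)\to J_f(\Q_p(i))$. The ring of integers of $\Q_p(i)$
is $\Z_p\oplus i\Z_p$, so the derivative of this map is an isomorphism of the
chosen lattices. The map thus preserves measure locally, and the quotient of
volumes in the lemma equals $\#\ker/\#\mathrm{coker}$.

The kernel is isomorphic to $J_f(\Q_p)[2]$. The norm identifies the cokernel
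with $\mathrm{Nm}\,J_f(\Q_p(i))/2J_f(\Q_p)$. The result follows from the equality
$\#(J_f(\Q_p)/2J_f(\Q_p))=|2|_p^{-g}\,\#J_f(\Q_p)[2]$.
\end{proof}

We compute the volumes on the singular model itself, without resolving it.

\begin{lemma}\label{class}
Let $K$ be a $p$-adic field with residue field $k$. Let $\cX$ be a flat
projective curve over $\cO_K$ whose generic fiber $C$ is smooth of genus $g$ and
whose special fiber is geometrically integral. Let $J$ be the Jacobian of $C$
and let $\cP=\Pic^0_{\cX/\cO_K}$. Then $C$ has a divisor of degree one, and there
is an exact sequence
\[
 0\to\cP(\cO_K)\to J(K)\to\bigoplus_x\Cl(\widehat\cO_{\cX,x})\to0,
\]
where $x$ runs over the singular points of the special fiber. For the measure
normalized by $H^1(\cX,\cO)$, we have
\[
 \vol J(K)=\frac{\#\cP(k)}{(\#k)^g}\prod_x\#\Cl(\widehat\cO_{\cX,x}).
\]
\end{lemma}

\begin{proof}
The group scheme $\cP$ is smooth and separated, with Lie algebra $H^1(\cX,\cO)$
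\cite[\S\S8.2, 8.4]{BLR}. So $\cP(\cO_K)$ has volume $\#\cP(k)/(\#k)^g$, and the
volume formula will follow from the exact sequence.

The special fiber has smooth points over every sufficiently large finite
extension of $k$. Lifting them gives a Cartier divisor of degree one on $\cX$. In
particular $J(K)=\Pic^0(C)$. Since $\cO_K$ has trivial Brauer group, we also have
$\cP(\cO_K)=\Pic^0(\cX)$.

The scheme $\cX$ is normal, because its generic fiber is normal and its special
fiber is reduced. By excellence, its complete local rings are normal too. The
special fiber is a principal prime divisor, so $\Cl(\cX)=\Pic(C)$. By faithful
flatness, a Weil divisor is Cartier exactly when it is principal in each
$\widehat\cO_{\cX,x}$. Hence
\[
 0\to\Pic(\cX)\to\Pic(C)\to\bigoplus_x\Cl(\widehat\cO_{\cX,x})
\]
is exact.

We claim that the last map is surjective. Put $B=\widehat\cO_{\cX,x}$, and let
$\pi$ be a uniformizer of $K$. By weak approximation, $\Cl(B)$ is generated by the
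primes $\mathfrak p$ of height one that do not contain $\pi$. For such a prime,
$B/\mathfrak p$ is complete and has finite length modulo $\pi$, so it is finite
over $\cO_K$. The morphism $\Spec B/\mathfrak p\to\cX$ is then finite, and is a
closed immersion modulo $\pi$. It is therefore a closed immersion. Its image is
a prime divisor that meets the special fiber only at $x$ and has formal germ
$\mathfrak p$ there. This proves the claim. Subtracting multiples of the Cartier
divisor of degree one shows that the map is still surjective in degree zero.
\end{proof}

If $\cX$ is a minimal Weierstrass cubic of an elliptic curve, then $\cP(\cO_K)$ is
the group of points with nonsingular reduction. In that case the class number of
the singular point is the Tamagawa number.

\begin{lemma}\label{constant}
For each place $v$, both $\eps_v(f)$ and the solubility of $C_f$ over $\Q_v$ are
locally constant in $f$ on the locus $\Delta\ne0$. If $p$ is odd and
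$p^2\nmid\Delta(f)$, then $\eps_p(f)=1$. If moreover $p$ is large in terms of $g$,
then $C_f(\Q_p)\ne\varnothing$.
\end{lemma}

\begin{proof}
The curves and their Jacobians form smooth proper families over the locus
$\Delta\ne0$. On points over a local field, these give proper submersions, which
are locally trivial. So solubility is locally constant, as are the volumes in
Lemma~\ref{volume} and the number $2^{\nu_\infty(f)}$ of components of $J_f(\R)$.

Suppose that $p$ is odd and $p^2\nmid\Delta(f)$. Then $\cX_f$ is regular with
geometrically integral special fiber, and remains so over unramified extensions.
By Lemma~\ref{class}, $J_f(K)=\cP(\cO_K)$ for every finite unramified $K/\Q_p$.
As $\cP$ is smooth with connected fibers, the unramified norm map is surjective,
by Lang's theorem and Hensel's lemma. The last assertion follows from the Weil
bound and Hensel's lemma.
\end{proof}

\section{Singular points in characteristic two}\label{sing}

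Every $\bar f\in V(\F_2)$ can be written uniquely as
\begin{equation}\label{uh}
 \bar f=u^2+xy\,h^2,
\end{equation}
where $u$ and $h$ are binary forms over $\F_2$ of degrees $g+1$ and $g$. If
$\bar f$ is uniformly distributed, then so is $h$. In this section we fix
$\bar f$ with $h\ne0$. Let $\Omega\subset V(\Z_2)$ be the set of its lifts, with
its uniform probability measure.

On either standard chart of $\PP^1$, the derivative of $\bar f$ is $h^2$. So the
curve $z^2=\bar f$ is geometrically integral. It has one singular point above
each closed point $c$ of $\PP^1_{\F_2}$ at which $h$ vanishes, and no others.

Let $m_c$ be the multiplicity of $h$ at such a point $c$, and let $W_c$ be the
ring of Witt vectors of its residue field. Choose a coordinate $t$ identifying
the complete local ring of $\PP^1_{\Z_2}$ at $c$ with $W_c[[t]]$, and choose a
generator of $\cO(g+1)$ over this ring. Dividing a form $f$ by the square of the
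generator gives a power series $f_c\in W_c[[t]]$. For $f\in\Omega$, the derivative
$f_c'$ is congruent modulo $2$ to a unit times $t^{2m_c}$.

For $\varphi\in W_c[[t]]$, put $B_\varphi=W_c[[t]][z]/(z^2-\varphi)$. Whenever the
three rings below are normal with finite class groups, define
\[
 \eps(\varphi)=(-1)^{\ord_2\left(\#\Cl(B_\varphi)\cdot\#\Cl(B_{-\varphi})\cdot
 \#\Cl(B_\varphi\otimes_{\Z_2}\Z_2[i])\right)}.
\]
This sign is unchanged by $W_c$-automorphisms of $W_c[[t]]$. The three models
$\cX_f$, $\cX_{-f}$ and $\cX_f\otimes\Z_2[i]$ have the same special fiber.
Lemmas~\ref{volume} and~\ref{class} therefore give
\begin{equation}\label{factor}
 \eps_2(f)=\pm\prod_{h(c)=0}\eps(f_c)\qquad(f\in\Omega),
\end{equation}
where the sign in front depends only on $\bar f$.

Each power series $f_c$ determines $f$. Nevertheless, these series become
independent once we allow changes of coordinate. The reason is that $\Omega$ is a
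versal deformation of all the singular points at once.

\begin{proposition}\label{indep}
For each zero $c$ of $h$, fix any lift $\varphi_c\in W_c[[t]]$ of $\bar f_c$, and
let $R_c$ be the group of polynomials over $W_c$ of degree less than $2m_c$. There
is a continuous map
\[
 \Omega\to\prod_cR_c,\qquad f\mapsto(P_c)_c,
\]
such that $f_c(t)=(\varphi_c+2P_c)(t+2\xi_c)$ for some $\xi_c\in W_c[[t]]$. This map
carries the measure on $\Omega$ to Haar probability measure, and it has a
continuous section through each point of $\Omega$.
\end{proposition}

\begin{proof}
Give all modules their $2$-adic metrics, and call a map \emph{short} if it
preserves congruences modulo every power of $2$. Suppose that $L$ is an
isomorphism of $2$-adically complete torsion-free $\Z_2$-modules and that $\Theta$
is short. By the contraction principle, $\Psi=L+2\Theta$ is a bijective isometry.
Its inverse $L^{-1}-2L^{-1}\Theta\Psi^{-1}$ is $L^{-1}$ plus twice a short map.

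Fix $c$ and drop it from the notation. Define $\Psi:R\oplus W[[t]]\to W[[t]]$ by
\[
 \Psi(P,\xi)=\tfrac12\bigl((\varphi+2P)(t+2\xi)-\varphi(t)\bigr).
\]
Write $\varphi^{[j]}=\varphi^{(j)}/j!\in W[[t]]$. Taylor's formula gives
\[
 \Psi(P,\xi)=P+\varphi'\xi+2\Bigl(\sum_{j\ge2}2^{j-2}\varphi^{[j]}\xi^j
 +\sum_{j\ge1}2^{j-1}P^{[j]}\xi^j\Bigr).
\]
The expression in parentheses is short. The linear map
$(P,\xi)\mapsto P+\varphi'\xi$ is an isomorphism, by Weierstrass division. We may
therefore define $(P_c,\xi_c)=\Psi^{-1}((f_c-\varphi_c)/2)$.

Now fix $f^*\in\Omega$ and write $f=f^*+2\eta$ with $\eta\in V(\Z_2)$. By the first
paragraph,
\[
 (P_c)_c=\text{constant}+\ell(\eta)+2\Theta_1(\eta),
\]
where $\Theta_1$ is short and $\ell(\eta)$ is the tuple of remainders of the
$\eta_c$ on division by the $\varphi_c'$. Modulo $2$, the linear map $\ell$
restricts a form of degree $n$ to the divisor of $h^2$. This divisor has degree
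$2g\le n+1$, so $\ell$ is surjective. Choose a complement $Y$ to $\ker\ell$ in
$V(\Z_2)$. On each coset of $Y$, the map $\eta\mapsto(P_c)_c$ is a bijective
isometry onto $\prod_cR_c$, again by the first paragraph. This gives the sections
and, by Fubini's theorem, the assertion about measures.
\end{proof}

We have $\eps(f_c)=\eps(\varphi_c+2P_c)$. By varying one $P_c$ at a time along a
section, and using \eqref{factor} and Lemma~\ref{constant}, we see that this
function of $P_c$ is locally constant on an open set of full measure. Hence the
factors in \eqref{factor} are independent random variables on $\Omega$.

When $m_c=1$, we can arrange that $\varphi_c$ is a cubic polynomial.

\begin{lemma}\label{normal}
If $m_c=1$, then the coordinate and the generator at $c$ can be chosen so that
$\bar f_c=(\bar r+\bar st)^2+t^3$, with $\bar r,\bar s$ in the residue field.
\end{lemma}

\begin{proof}
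Coordinates and generators lift, so we may work modulo $2$. We have
$\bar f_c=\alpha_0+\alpha_2t^2+\alpha_3t^3+\cdots$ with $\alpha_3\ne0$. Changing the
generator multiplies this series by an arbitrary square unit, so we may assume
that $\alpha_3=1$.

To remove the term in $t^4$, multiply by a suitable square $1+at^4$ if
$\alpha_0\ne0$, or by $1+at^2$ if $\alpha_0=0\ne\alpha_2$. If $\alpha_0=\alpha_2=0$,
substitute $t+at^2$ for $t$. For $j\ge3$, substituting $t+at^j$ for $t$ adds
$at^{j+2}$ and terms of higher order, since $2j>j+2$. We can thus remove all the
remaining terms of degree greater than four in succession.
\end{proof}

\section{The sign attached to a cusp}\label{cusp}

Let $k=\F_q$ with $q=2^d$. Let $W$ be its ring of Witt vectors, with fraction
field $K$. Set
\[
 \kappa_d=\begin{cases}1/q&\text{if $d$ is odd},\\
 (2q+2)/q^2&\text{if $d$ is even.}\end{cases}
\]
Thus $\kappa_1=1/2$, $\kappa_2=5/8$, and $\kappa_d<5/32$ for $d\ge3$.

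\begin{proposition}\label{mean}
Fix $r,s\in W$, and let $b,e\in W$ be independent and Haar distributed. Put
$\varphi=(r+st)^2+t^3+2bt+2e$. Then the mean of $\eps(\varphi)$ has absolute value
at most $\kappa_d$.
\end{proposition}

\begin{proof}
For almost all $(b,e)$, the equations $z^2=\varphi(t)$ and $z^2=-\varphi(-t)$ define
elliptic curves $E$ and $E'$ over $K$. On substituting $z=w+r\pm st$, they become
\begin{align*}
 E:&\quad w^2+2stw+2rw=t^3+2bt+2e,\\
 E':&\quad w^2-2stw+2rw=t^3-2s^2t^2+2(b+2rs)t-2(e+r^2).
\end{align*}
The three rings defining $\eps(\varphi)$ are the complete local rings at the
singular points of these two models and of the first model over $W[i]$. We apply
Tate's algorithm \cite[IV.9]{Si}. In each case treated below it stops before its
final step, so the models are minimal. The three class numbers are then the
Tamagawa numbers of $E/K$, $E'/K$ and $E/K(i)$.

Write $e=\beta^2+2e_1$, where $\beta$ is a Teichm\"uller representative. Then
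$\bar\beta\in k$, $e_1\in W$ and $b\in W$ are independent and uniform. Put
\[
 \gamma=\bar\beta(\bar\beta+\bar r)\in k.
\]

Over $K$, all the Weierstrass coefficients $a_j$ of both equations are even, so
$b_8\equiv-a_4^2\pmod8$. Hence $E$ has type II, with Tamagawa number $1$, if
$\bar\beta\ne0$. It has type III, with Tamagawa number $2$, if
$\bar\beta=0\ne\bar b$. The same holds for $E'$ with $\bar\beta+\bar r$ in place of
$\bar\beta$.

Over $K(i)$, use the uniformizer $\pi=1+i$. Replacing $w$ by $w+\pi\beta$ turns the
equation of $E$ into
\[
 w^2+2stw+2(r+\pi\beta)w=t^3+2(b-\pi s\beta)t+4e_1-2\pi\beta(i\beta+r).
\]
Here $\pi$ divides $a_1$ and $a_2$, $\pi^2$ divides $a_3$ and $a_4$, and $\pi^3$
divides $a_6$. We are at Step~6 of the algorithm, whose auxiliary cubic is
\[
 T^3+\bar bT+\gamma,
\]
of discriminant $\gamma^2$. We distinguish three cases.

\medskip\noindent
\emph{Case 1: $\gamma\ne0$.} Both curves have type II over $K$. Over $K(i)$ the type
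is $\mathrm I_0^*$, and the Tamagawa number is one more than the number of roots of
the cubic in $k$. So $\eps(\varphi)$ is the sign of the Frobenius permutation of
the three roots. The quadratic resolvent of the cubic is
$Y^2+\gamma Y+\bar b^3+\gamma^2$. Therefore
\[
 \eps(\varphi)=\psi(1+\bar b^3/\gamma^2),\qquad\text{where }
 \psi(a)=(-1)^{\Tr_{k/\F_2}a}.
\]

If $d$ is odd, then cubing permutes $k$, and the sum over $\bar b$ vanishes. If $d$
is even, then
\[
 \sum_{\bar b\in k}\psi(\bar b^3/\gamma^2)=\sum_\chi\chi(\gamma^2)G(\chi),
\]
where $\chi$ runs over the two characters of $k^\times$ of order three, and the
Gauss sums $G(\chi)$ have absolute value $\sqrt q$. The sum of $\chi(\gamma^2)$ over
$\bar\beta$ vanishes if $\bar r=0$. If $\bar r\ne0$, it is a root of unity times the
Jacobi sum of $(\chi^2,\chi^2)$, which has absolute value $\sqrt q$.

Thus Case~1 contributes nothing to the mean unless $d$ is even and $\bar r\ne0$,
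and then it contributes at most $2q/q^2$ in absolute value.

\medskip\noindent
\emph{Case 2: $\gamma=0$ and $\bar r\bar b\ne0$.} One of $E,E'$ has type II over $K$,
and the other has type III. The cubic is $T(T+\bar\tau)^2$, where $\tau$ is the
Teichm\"uller representative of $\sqrt{\bar b}$. Replace $t$ by $t+\pi\tau$. The
first quadratic in Step~7 of the algorithm is then
\[
 Y^2+\bar rY+\bar e_1+\alpha,
\]
where $\alpha\in k$ does not depend on $e_1$. It is separable, so the type over
$K(i)$ is $\mathrm I_1^*$. The Tamagawa number is $4$ if the quadratic splits over
$k$, and $2$ otherwise. Each alternative holds for half of the values of
$\bar e_1$. So Case~2 contributes nothing to the mean.

\medskip\noindent
\emph{Case 3: all other parameters.} These have measure $2/q^2$ if $\bar r\ne0$,
and $1/q$ if $\bar r=0$. We bound their contribution by their measure.

\medskip
Adding the three contributions gives the result.
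\end{proof}

\section{Averages over $\Z_2$}\label{average}

For a nonzero binary form $h$ over $\F_2$, put
\[
 \kappa(h)=\prod_{c\text{ a simple zero of }h}\kappa_{\deg c},
\]
and put $\kappa(0)=1$. For each place $v$, let $S_v$ be the set of forms with
$C_f(\Q_v)\ne\varnothing$, and let $T_v=S_v\cap(-S_v)$.

\begin{theorem}\label{two}
Let $\bar f$ and $h$ be as in \eqref{uh}, and let $\Omega$ be the set of lifts of
$\bar f$.
\begin{enumerate}
\item The mean of $\eps_2$ on $\Omega$ has absolute value at most $\kappa(h)$.
\item If $xy(x+y)\nmid h$, then $\Omega\subset T_2$.
\item The mean of $\mathbf 1_{T_2}\eps_2$ on $\Omega$ has absolute value at most
$8\kappa(h)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $h\ne0$. At each simple zero of $h$, use Lemma~\ref{normal} to
take $\varphi_c=(r+st)^2+t^3$. Part~1 then follows from \eqref{factor} and
Propositions~\ref{indep} and~\ref{mean}.

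In Part~2, the form $h$ is nonzero at some point of $\PP^1(\F_2)$. The expansion of
$f\in\Omega$ at that point is $a_0+a_1t+\cdots$ with $a_1$ odd. By Hensel's lemma
it maps $2\Z_2$ onto $a_0+2\Z_2$, which contains either $0$ or both of $\pm1$. So
$f\in T_2$.

For Part~3, it remains to consider the case where $h$ vanishes at all three
points of $\PP^1(\F_2)$. The curve $C_{\pm f}$ has a $\Q_2$-point exactly when
$\pm f_c$ takes a square value on $2\Z_2$ for one of these three points $c$. The
substitution $t\mapsto t+2\xi_c(t)$ permutes $2\Z_2$. Hence $\mathbf 1_{T_2}$ is a
function of the three polynomials $P_c$ with $\deg c=1$. By independence, the mean
is bounded by the product of $\kappa_{\deg c}$ over the simple zeros of degree at
least two. This product is at most $8\kappa(h)$.
\end{proof}

\begin{lemma}\label{kappa}
Let $h$ run over the $2^{g+1}$ binary forms of degree $g$ over $\F_2$. Then the
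mean of $\kappa(h)$ is $O((3/4)^g)$. Moreover, the quantity
\[
 \lambda_g=2^{-g-1}\sum_{xy(x+y)\nmid h}(1-\kappa(h))
\]
satisfies $\lambda_1=3/8$ and $\lambda_g\ge21/64$ for all $g$.
\end{lemma}

\begin{proof}
Summing over nonzero forms of all degrees gives
\[
 \sum_h\kappa(h)Z^{\deg h}=\prod_c\Bigl(1+\kappa_{\deg c}Z^{\deg c}
 +\frac{Z^{2\deg c}}{1-Z^{\deg c}}\Bigr).
\]
There are $O(2^d)$ closed points of degree $d$, and $\kappa_d=O(2^{-d})$. So the
product converges at $Z=2/3$, which proves the first assertion.

There are three linear forms over $\F_2$ and one irreducible quadratic form $Q$.
The letters $l,l'$ will denote distinct linear forms. For $j\ge3$ there are
$3\cdot2^{j-2}$ squarefree forms of degree $j$. If the simple zeros of $h$ have
total degree at least $3$, then $\kappa(h)\le5/16$. If they have total degree at
least $4$, then $\kappa(h)\le5/32$. For $g\le5$ we keep the following forms, none of
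which is divisible by $xy(x+y)$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|p{8.3cm}|l}
$g$&forms&$2^{g+1}\lambda_g$\\\hline
1&the three forms $l$&$=3\cdot\frac12$\\
2&the three forms $ll'$, and $Q$&$=3\cdot\frac34+\frac38$\\
3&five squarefree forms, and the six forms $l^2l'$
 &$\ge5\cdot\frac{11}{16}+6\cdot\frac12$\\
4&twelve squarefree forms, and the three forms $l^2Q$
 &$\ge12\cdot\frac{27}{32}+3\cdot\frac38$\\
5&$23$ squarefree forms, and the twelve products of some $l^2$ with a squarefree
 cubic prime to $l$&$\ge35\cdot\frac{11}{16}$
\end{tabular}
\end{center}
In each row, $\lambda_g\ge21/64$.

For $g\ge6$, consider the forms that are squarefree or are $l^2$ times a
squarefree form. There are $21\cdot2^{g-4}$ of them, and the simple zeros of each
have total degree at least $g-3\ge3$. At most $2^{g-2}$ of them are divisible by
$xy(x+y)$. Hence $\lambda_g\ge\frac{17}{32}\cdot\frac{11}{16}>\frac{21}{64}$.
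\end{proof}

Summing Theorem~\ref{two} over the residue classes modulo $2$, we obtain
\begin{equation}\label{lambda}
 \mu_2(A)-\Bigl|\int_A\eps_2\,d\mu_2\Bigr|\ge\lambda_g
 \qquad\text{for $A=T_2$ and for $A=V(\Z_2)$}.
\end{equation}
Indeed, a class with $xy(x+y)\nmid h$ contributes at least $1-\kappa(h)$ times its
measure, and every other class contributes at least $0$. We also obtain
\begin{equation}\label{decay}
 \int_A\eps_2\,d\mu_2=O((3/4)^g)
\end{equation}
when $A$ is $T_2$ or any union of classes modulo $2$. The implied constant is
absolute.

\section{Local solubility of a curve and its twist}\label{sol}

Put $\beta_v=1-\mu_v(S_v)$ and $\rho_v=\mu_v(T_v)/\mu_v(S_v)$. Since $\mu_v$ is
invariant under $f\mapsto-f$, we have
\begin{equation}\label{rho}
 1\ge\rho_v\ge1-\frac{\beta_v}{1-\beta_v}.
\end{equation}
Local densities of this kind were studied by Poonen and Stoll \cite[\S9]{PS}. We
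need only the following bounds.

\begin{proposition}\label{local}
For all $g$, we have $\rho_\infty>3/4$. The product of the $\rho_p$ over the odd
primes exceeds $0.72$ if $g=1$, and exceeds $0.816$ if $g\ge2$. Finally,
$\liminf_{g\to\infty}\prod_v\rho_v>0.9$.
\end{proposition}

\begin{proof}
\emph{The real place.} By symmetry, $\beta_\infty$ is the probability that $f$ is
positive definite. This requires $f_0,f_n>0$ and $f(1,\pm1)>0$. The second
condition reads $t+A>|B|$, where
\[
 t=f_0+f_n,\qquad A=f_2+f_4+\cdots+f_{n-2},\qquad B=f_1+f_3+\cdots+f_{n-1}.
\]
The variables $A$ and $B$ are independent and symmetric, with densities at most
$1/2$. The triangle $\{A<0,\ |A|+|B|<t\}$ has area $t^2$. So for given $t>0$, the
condition has probability at most $1/2+t^2/4$. Given that $f_0,f_n>0$, the mean of
$t^2$ is $7/6$. Hence $\beta_\infty\le\frac14(\frac12+\frac7{24})<\frac15$, and
$\rho_\infty>3/4$.

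\medskip\noindent
\emph{Odd primes.} If $f\notin S_p$, then at each point of $\PP^1(\F_p)$ the
reduction of $f$ either takes a nonsquare value or vanishes to order at least
two. We also use that the restriction of a random form to a divisor of degree at
most $n+1$ is uniformly distributed.

Let $a=(p-1)/(p+1)$. For $x\in\PP^1(\F_p)$, let $Y_x=-1$ if $f(x)$ is a nonzero
square modulo $p$, and let $Y_x=a$ otherwise. These variables have mean $0$ and
variance $a$, and any four of them are independent. Thus
$Y=1+\sum_xY_x+\sum_{\{x,x'\}}Y_xY_{x'}$, where the last sum is over pairs of
distinct points, has mean square
\[
 \sigma=1+(p+1)a+\binom{p+1}2a^2>1+\frac{p(p-1)}2.
\]
If $f\notin S_p$, then $Y=\sigma$. Hence $\beta_p\le1/\sigma$, and
\begin{equation}\label{allp}
 \rho_p\ge1-\frac2{p(p-1)}.
\end{equation}
The sum of $2/(p(p-1))$ over $11\le p\le23$ is less than $0.0482$. The sum over
$p\ge29$ is at most the sum of $2/(m(m-2))$ over odd $m\ge29$, which is $1/27$.
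Therefore $\prod_{p\ge11}\rho_p>0.914$.

For $p=3$, sum over the possible sets of multiple zeros in $\PP^1(\F_3)$. Since
$-1$ is the only nonsquare, this gives
\[
 \beta_3\le\sum_{j=0}^4\binom4j3^{-\min(4+j,\,n+1)}.
\]
The right side is $2/27$ if $g=1$, and is at most $86/2187$ if $g\ge2$. If $g\ge2$,
the values at any seven points are independent, so $\beta_5\le(3/5)^6$ and
$\beta_7\le(4/7)^7$. If $g=1$, we use \eqref{allp} at $5$ and $7$. By \eqref{rho},
the product over the odd primes is at least
\begin{align*}
 0.92\cdot0.9\cdot0.952\cdot0.914&>0.72&&(g=1),\\
 0.959\cdot0.951\cdot0.979\cdot0.914&>0.816&&(g\ge2).
\end{align*}

\medskip\noindent
\emph{Large genus.} Dembo, Poonen, Shao and Zeitouni \cite{DPSZ} proved that the
probability that our random real form has no real zero tends to $0$ as
$n\to\infty$. So $\beta_\infty\to0$.

For odd $p$ and $n\ge2p+1$, the values and first derivatives at all points of
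$\PP^1(\F_p)$ are independent. Hence
\[
 \beta_p\le\Bigl(\frac{p-1}{2p}+\frac1{p^2}\Bigr)^{p+1}<2^{-p-1}.
\]
For large $g$ this gives $\rho_3>0.959$ and $\rho_5>0.992$. It also gives
$\liminf_g\prod_{p\ge7}\rho_p>0.994$, because \eqref{allp} controls the tail of the
product uniformly in $g$.

For $p=2$, let $a_0+a_1t+a_2t^2+\cdots$, with $t\in2\Z_2$, be the expansion of $f$ on
one of the three residue discs. It takes a square value in each of the following
disjoint cases:
\begin{enumerate}
\item[(i)] $a_1$ is odd, as in the proof of Theorem~\ref{two};
\item[(ii)] $a_1$ is even and $a_0\equiv1\pmod8$, at $t=0$;
\item[(iii)] $a_1$ is even, $a_0\equiv5\pmod8$ and $a_1/2+a_2$ is odd, at $t=2$;
\item[(iv)] $a_1\equiv2\pmod4$ and $4\mid a_0$, since then the values on $4\Z_2$ fill
out $a_0+8\Z_2$, which contains $0$ or $4$.
\end{enumerate}
Their total probability is
$\frac12+\frac1{16}+\frac1{32}+\frac1{16}=\frac{21}{32}$. For $n\ge8$, the triples
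$(a_0,a_1,a_2)$ of the three discs are independent. So $\beta_2\le(11/32)^3$ and
$\rho_2>0.957$. To finish, note that
$0.957\cdot0.959\cdot0.992\cdot0.994>0.9$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We pass from local averages to global ones by the usual sieve.

\begin{lemma}\label{sieve}
Fix $g$. Let $\phi_p:V(\Z_p)\to[-1,1]$ and $\phi_\infty:V(\R)\to[-1,1]$ be locally
constant on the locus $\Delta\ne0$. Suppose that, for all large $p$, we have
$\phi_p(f)=1$ whenever $p^2\nmid\Delta(f)$. Then the mean of $\prod_v\phi_v(f)$ over
$f\in V(\Z)$, ordered by height, exists and equals $\prod_v\int\phi_v\,d\mu_v$.
\end{lemma}

\begin{proof}
The function $\phi_\infty$ is invariant under positive scaling, and the locus
$\Delta=0$ is closed and of measure zero at every place. So the assertion for the
product over $v=\infty$ and $p\le M$ follows by counting lattice points in residue
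classes. For large $M$, this product agrees with the full product unless
$p^2\mid\Delta(f)$ for some $p>M$. Now let $M\to\infty$ and apply
Theorem~\ref{tail}.
\end{proof}

By Lemma~\ref{constant}, this applies to the functions $\eps_v$, to the indicator
functions of $S_v$ and $T_v$, and to their products.

\begin{proof}[Proof of Theorem~\ref{parity}]
By Theorem~\ref{morgan} and Lemma~\ref{sieve}, the set $\Sigma$ has density
\[
 \frac12\Bigl(1-\prod_v\int\eps_v\,d\mu_v\Bigr).
\]
The product is at most $|\int\eps_2\,d\mu_2|$ in absolute value. This is at most
$1-21/64$ by \eqref{lambda} and Lemma~\ref{kappa}, and it is $O((3/4)^g)$ by
\eqref{decay}. The last assertion holds because each parity occurs for exactly
half of the switching forms of any given height.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{selmer}]
By Lemma~\ref{sieve}, the set $\cS$ has density $\prod_v\mu_v(S_v)>0$. By the same
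lemma and Theorem~\ref{morgan}, the set $\cS\cap(-\cS)\cap\Sigma$ has density
\[
 \frac12\Bigl(\prod_v\mu_v(T_v)-\prod_v\int_{T_v}\eps_v\,d\mu_v\Bigr)
 \ge\frac12\Bigl(\mu_2(T_2)-\Bigl|\int_{T_2}\eps_2\,d\mu_2\Bigr|\Bigr)
 \prod_{v\ne2}\mu_v(T_v).
\]
Proposition~\ref{reduce} now gives
\[
 \delta_g\ge\frac18\cdot
 \frac{\mu_2(T_2)-\bigl|\int_{T_2}\eps_2\,d\mu_2\bigr|}{\mu_2(S_2)}
 \prod_{v\ne2}\rho_v.
\]
By \eqref{lambda}, the middle factor is at least $\lambda_g$. Lemma~\ref{kappa} and
Proposition~\ref{local} then show that
\[
 \delta_1\ge\frac18\cdot\frac38\cdot\frac34\cdot0.72>\frac1{40},\qquad
 \delta_g\ge\frac18\cdot\frac{21}{64}\cdot\frac34\cdot0.816>\frac1{40}
 \quad(g\ge2).
\]
Since $\mu_2(S_2)\ge\lambda_g\ge21/64$, equation \eqref{decay} shows that the middle
factor is also equal to $\rho_2+O((3/4)^g)$. Hence
\[
 \liminf_{g\to\infty}\delta_g\ge\frac18\liminf_{g\to\infty}\prod_v\rho_v
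 >\frac9{80}>\frac19.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eighth}]
The curve $z^2=f$ is geometrically integral modulo $p$ unless the reduction of
$f$ is a constant times a square. This exception has probability $p^{-g-1}$. If
it occurs at no prime and $f$ is indefinite, then $f\in\cD\cap(-\cD)$ by
Lemma~\ref{class}. By Lemma~\ref{sieve}, the lower density of $\cD\cap(-\cD)$ is
therefore at least
\[
 (1-2\beta_\infty)\prod_p(1-p^{-g-1}),
\]
which tends to $1$ as $g\to\infty$. By Theorem~\ref{parity}, the set
$\cD\cap(-\cD)\cap\Sigma$ then has lower density $1/2-o(1)$. The first assertion
follows from Proposition~\ref{reduce} with $F=\cD$.

For the second assertion, recall that a discriminant is congruent to $0$ or $1$
modulo~$4$. So the condition $4\nmid\Delta(f)$ depends only on $f$ modulo $2$. By
Lemma~\ref{sieve} and \eqref{decay}, the mean of $\mathbf 1_{\cU}\prod_v\eps_v$ is
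$O((3/4)^g)$. The density of $\cU$ exceeds $1/5$ for every $g$. Hence the switching
forms make up a proportion $1/2+o(1)$ of $\cU$, and the forms in $\cD\cap(-\cD)$
make up a proportion $1-o(1)$ of $\cU$. Since $\cU=-\cU$, Proposition~\ref{reduce}
with $F=\cD\cap\cU$ completes the proof.
\end{proof}

\end{document}
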